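# Global wave maps from random data above half a derivative, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the wave maps equation on $\mathbb R^{1+d}$, $d\ge2$, with any real-analytic target, is globally well-posed and scatters with high probability for Wiener randomizations of small data of any Sobolev regularity $s>1/2$. The scaling-critical exponent is $d/2$. We also show that the theorem fails for $s<1/2$. The proof rests on a general convergence theorem for random Picard series and uses neither a gauge transform nor nonlinear smoothing.

## 1. Introduction

Let $\Box=\partial_t^2-\Delta$ and $\mathcal N(u,v)=\partial_tu\,\partial_tv-\nabla u\cdot\nabla v$. Fix a point of an $n$-dimensional real-analytic Riemannian manifold. Choose analytic coordinates centred there in which the Christoffel symbols vanish at the origin, for example normal coordinates. The wave maps equation is
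$$\Box\phi^i=-\Gamma^i_{jk}(\phi)\,\mathcal N(\phi^j,\phi^k),\qquad \phi:\mathbb R^{1+d}\to\mathbb R^n. \tag{1}$$

### Previous results

Equation (1) is locally well-posed in $H^s\times H^{s-1}$ for $s>d/2$ [KM, KS]. Small data give global solutions in $\dot B^{d/2}_{2,1}$ [Ta1, CH] and in $\dot H^{d/2}$ [T1, Kr, Ta2]. Scaling stops the deterministic Sobolev theory at $d/2$.

For random data, the closest results are the following.

- Burq and Krieger [BK] treated the smoothed model $\Box u=\mathcal N(|D|^{-\alpha}u,|D|^{-\alpha}u)$ on $\mathbb R^{1+3}$, with $0<\alpha<1/4$. Using three successive randomizations, they obtained global solutions almost $\alpha/2$ derivatives below scaling. They noted that the wave maps case $\alpha=0$ needs different techniques.
- Chanillo, Czubak, Mendelson, Nahmod and Staffilani [C+] bounded each Picard iterate, locally in time, for quadratic derivative wave equations in $H^1(\mathbb R^2)$.
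- Bringmann [Br1] proved almost sure local well-posedness for the nonlinearity $|\nabla u|^2$ on $\mathbb R^{1+3}$ when $s\ge1.984$.
- Krieger, Lührmann and Staffilani [KLS] constructed small global solutions of the four-dimensional Maxwell–Klein–Gordon system a small fraction of a derivative below scaling.
- Wave maps with Brownian data have been studied for $d=1$ [BLS, BJ, Br2].

To my knowledge, no probabilistic well-posedness result below scaling, local or global, was known for wave maps into a curved target in any dimension $d\ge2$.

### New results

Fix an even $0\le\varphi\in C_c^\infty((-1,1)^d)$ with $\sum_{k\in\mathbb Z^d}\varphi(\xi-k)=1$. Let $g_k,\tilde g_k$ be standard complex Gaussians, independent except for $g_{-k}=\overline{g_k}$ and $\tilde g_{-k}=\overline{\tilde g_k}$. The Wiener randomization of $\mathbb R^n$-valued data $f=(f_0,f_1)$ is
$$f^\omega=\sum_k\big(g_k\varphi(D-k)f_0,\ \tilde g_k\varphi(D-k)f_1\big).$$
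It does not improve Sobolev regularity (see [BT]). Let $f_J^\omega$ be the sum over $|k|\le2^J$.

Put $\mathcal H^s=H^s\times H^{s-1}$ for $d\ge3$. For $d=2$ we add a low-frequency condition and put $\mathcal H^s=H^s\times(H^{s-1}\cap\dot H^{-1/2})$. Solutions are measured in
$$\|\phi\|_{\mathcal E^r}=\|\phi\|_{C^r(\mathbb R^{1+d})}+\sup_t\|\nabla_{t,x}\phi(t)\|_{E^r},\qquad \|u\|_{E^r}=\big\||\xi|^{\frac d2-1}\langle\xi\rangle^{r-\frac d2}\hat u\big\|_{L^2}.$$
Thus $E^r$ is $H^{r-1}$ at high frequencies and is scale invariant at low frequencies.

**Theorem 1.** *Let $d\ge2$ and $1/2<r<s$. There are $\varepsilon_0,C>0$ with the following property. If $T\ge1$ and $T\|f\|_{\mathcal H^s}\le\varepsilon_0$, then with probability at least $1-e^{-T^2}$:*

1. *For every $J$, (1) has a global smooth solution $\phi_J$ with data $f^\omega_J$. These converge in $\mathcal E^r$ to a global solution $\phi$ with data $f^\omega$.*
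2. *The Picard series converges. That is, $\phi=\sum_{N\ge1}\phi^{(N)}$, where $\phi^{(N)}=\lim_J\phi_J^{(N)}$ is homogeneous of degree $N$ in the data and $\|\phi^{(N)}\|_{\mathcal E^r}\le(CT\|f\|_{\mathcal H^s})^N$.*
3. *There are free waves $\phi_\pm$ with $\|\nabla_{t,x}(\phi-\phi_\pm)(t)\|_{E^r}\to0$ as $t\to\pm\infty$.*

*If $f'$ satisfies the same smallness condition, then with probability at least $1-e^{-T^2}$ both solutions exist and*
$$\|\phi-\phi'\|_{\mathcal E^r}\le CT\|f-f'\|_{\mathcal H^s}. \tag{2}$$

Section 7 gives the meaning of the equation at this regularity and a class in which $\phi$ is unique. By (2), every approximation of $f$ in $\mathcal H^s$ leads to the same solution.

In three dimensions the theorem gains almost a full derivative over scaling. In every dimension it covers the energy regularity $s=1$, as well as data of infinite energy. The exponent $1/2$ cannot be lowered.

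**Theorem 2.** *Let the target be $S^2$ in stereographic coordinates, let $\varphi=1$ near $0$, and let $s<1/2$. There is a Schwartz function $\Psi(t,x)$ with the following properties.*

1. *For some $f\in\mathcal H^s$, which may be taken arbitrarily small, $|\langle\phi_J^{(3)},\Psi\rangle|\to\infty$ almost surely.*
2. *For every $\epsilon>0$ there are distinct Schwartz data $f_k,f_k'\to0$ in $\mathcal H^s$ such that, with probability at least $1/2$, the two solutions are global and smooth and $|\langle\phi-\phi',\Psi\rangle|\ge\|f_k-f_k'\|_{\mathcal H^s}^\epsilon$.*

We do not address large data, the endpoint $s=1/2$, or renormalized solutions below it.

### Method

The Picard series is a sum over binary trees. We add the dyadic blocks of the data one at a time, conditioning on the earlier blocks. At stage $j$, trees with at most about $j^3$ leaves are estimated probabilistically. Larger trees are estimated deterministically, with a loss per leaf whose product over all stages converges. This reduces the problem to bilinear estimates in which one factor behaves as if its frequencies lay in a unit cube. Such estimates cost half a derivative in every dimension.

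Conditioning on lower frequencies is an idea of Bringmann [Br1], developed to all orders by Deng, Nahmod and Yue [DNY]. The use of $U^2$ for wave maps follows Candy and Herr [CH]. Lemma 7 is a variant of Tao's inverse theorem [T2], for which we give a short direct proof.

## 2. A theorem on random trees

The *spectrum* of a function is the support of its space-time Fourier transform. A function has *width* at most $K$ if its spatial frequencies lie in some axis-parallel cube of side $K$. It has *height* at most $\Lambda$ if its spectrum lies in $\{|\tau|,|\xi|\le\Lambda\}$.

Let $\mathcal X$ be a vector space of functions with compact spectrum, with a norm $\|\cdot\|_X$ and a seminorm $\|\cdot\|_Z$. Put $\|u\|_Y=\max(\|u\|_X,\|u\|_Z)$. Let $B_1,B_2:\mathcal X\times\mathcal X\to\mathcal X$ be bilinear. We assume, for some $C_0\ge2$:

**(S)** Width and height are subadditive under $B_1,B_2$.

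**(A)** $\|B_i(u,v)\|_X\le C_0\min(\|u\|_X\|v\|_Y,\ \|u\|_Y\|v\|_X)$.

**(B)** $\|u\|_Y\le K^{C_0}\|u\|_X$ if $u$ has width at most $K$, where $K\ge2$.

**(C)** Let $H_1,\dots,H_D$ be orthonormal polynomials of degree at most $k$ in independent Gaussians, with $k\ge1$. Let $u_1,\dots,u_D$ have height at most $\Lambda$, with $\Lambda\ge2$. Then for $p\ge\max(6,\log D)$,
$$\Big\|\sum H_iu_i\Big\|_{L^2(\Omega;Z)}\le p^{C_0k}\Lambda^{C_0/p}\Big(\sum\|u_i\|_Y^2\Big)^{1/2}.$$

A *tree* is an expression built from elements of $\mathcal X$, its *leaves*, by repeated use of $B_1$ and $B_2$.

Let $I_j$, $j\ge0$, be disjoint sets with $|I_j|\le C_02^{dj}$, and let $g_\nu$ be independent standard real Gaussians. For $1\le l\le C_0$ let
$$F_{j,l}=\sum_{\nu\in I_j}g_\nu(e^+_{\nu,l}+e^-_{\nu,l}).$$
The *packets* $e^\pm_{\nu,l}$ are deterministic, with width at most $2$, height at most $C_02^j$, and $X$ norm at most $a_\nu$. We say that $F_{j,l}$ and its packets have *level* $j$. Assume that, for some $\sigma>0$,
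$$\sum_{\nu\in I_j}a_\nu^2\le2^{-2\sigma j},\qquad \mathbb E\|F_{j,l}\|_X^2\le2^{-2\sigma j}.$$

**Theorem 3.** *There is $C=C(C_0,d,\sigma)$ such that for $T\ge1$, with probability at least $1-e^{-T^2}$, every tree $\mathcal T$ with leaves $F_{j_1,l_1},\dots,F_{j_N,l_N}$ satisfies*
$$\|\mathcal T\|_Y\le\prod_{i=1}^N CT\,2^{-\sigma j_i/2}.$$

Dividing $B_i$ by $C_0$, we may take the constant in (A) to be $1$. Given weights $W$ on leaves, $W(\mathcal T)$ denotes their product over the leaves of $\mathcal T$.

**Lemma 4.** *Consider trees whose leaves come from a set of functions of width at most $K$, where $K\ge2$. Suppose that $\|\mathcal T\|_Y\le W(\mathcal T)$ for all trees with at most $N_0$ leaves. Then every tree with $N$ leaves satisfies*
$$\|\mathcal T\|_Y\le e^{\eta N}W(\mathcal T),\qquad \eta=4C_0\log(eN_0K)/N_0.$$

*Proof.* The choice of $\eta$ gives
$$C_0\log(lK)\le\tfrac12\eta\sqrt{N_0l}\qquad(l\ge N_0). \tag{3}$$
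Put $h(N)=(N-\sqrt{N_0N})_+$. We prove by induction that $\|\mathcal T\|_X\le e^{\eta h(N)}W(\mathcal T)$.

Let $N>N_0$, and let the two subtrees at the root have $l$ and $N-l$ leaves, with $l\le N-l$. Apply (A) with the smaller subtree in $Y$. If $l\le N_0$, the claim follows because $h$ is nondecreasing. If $l>N_0$, use (B), (3) and
$$h(N)-h(N-l)-h(l)=\sqrt{N_0}\,\big(\sqrt l+\sqrt{N-l}-\sqrt N\big)\ge\tfrac12\sqrt{N_0l}.$$
One more application of (B) and (3) gives the $Y$ bound. ∎

*Proof of Theorem 3.* Set
$$N_j=(j+2)^3,\qquad \epsilon_j=\frac{\sigma}{4(j+2)^2},\qquad t_j=\sum_{0\le i\le j}\epsilon_i\le\frac\sigma4.$$
Let $\eta_j$ be given by Lemma 4 with $N_0=N_j$ and $K=2C_02^j$. Then $\eta_j\lesssim(j+2)^{-2}$, so $A_j=A_{-1}\exp(\sum_{i\le j}\eta_i)$ is bounded. Here $A_{-1}$ is a large constant.

At stage $j$ the allowed leaves are the $F_{i,l}$ with $i\le j$ and the packets of level greater than $j$. Their weights are
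$$W_j(F_{i,l})=A_jC_1T2^{-\sigma i/2},\qquad W_j(e^\pm_{\nu,l})=A_j2^{t_ji}a_\nu\quad(\nu\in I_i).$$
Let $\Omega_j$ be the event that $\|\mathcal T\|_Y\le W_j(\mathcal T)$ for all trees of stage $j$. It depends only on the Gaussians of level at most $j$. The event $\Omega_{-1}$ is certain, by (B) and Lemma 4 with $N_0=1$.

Condition on the Gaussians of level less than $j$, and assume that $\Omega_{j-1}$ holds. Let $\mathcal T$ be a tree of stage $j$ with at most $N_j$ leaves, of which $k\ge1$ have level $j$. Let $J\ge j$ be its highest level, and let $W$ be the product of $W_{j-1}$ over the leaves not of level $j$. Expanding the level $j$ leaves into packets produces trees of stage $j-1$. Hence
$$\mathcal T=\sum g_{\nu_1}\cdots g_{\nu_k}\mathcal T_{\nu_1\dots\nu_k},\qquad \|\mathcal T_{\nu_1\dots\nu_k}\|_Y\le W\prod_{i=1}^k 2A_{j-1}2^{t_{j-1}j}a_{\nu_i}.$$

Write $\mathcal T=\sum H_iu_i$ in the orthonormal Hermite basis. Monomials have nonnegative Hermite coefficients. So $\|u_i\|_Y$ is at most the corresponding coefficient of the scalar polynomial $W(2A_{j-1}2^{t_{j-1}j}\sum a_\nu g_\nu)^k$. By Parseval,
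$$\Big(\sum\|u_i\|_Y^2\Big)^{1/2}\le W\big(\sqrt{8k}\,A_{j-1}2^{(t_{j-1}-\sigma)j}\big)^k.$$

Take $p=C_2(j+2)^5$ with $C_2$ large. The number $D$ of basis polynomials satisfies $\log D\lesssim(j+2)^4$. The height $\Lambda=C_0N_j2^J$ satisfies $\Lambda^{C_0/p}\le2\cdot2^{\epsilon_jJ/2}$.

To each homogeneous chaos apply (C) and then Borell's inequality [Bo]. The latter says that $\|P\|_{L^q}\le q^{k/2}\|P\|_{L^2}$ for $q\ge2$ and any homogeneous Gaussian chaos $P$ of degree at most $k$ with coefficients in a seminormed space. We obtain
$$\|\mathcal T\|_{L^{pT^2}(\Omega;Z)}\le2^{\epsilon_jJ/2}\,W\big(Tp^CA_{j-1}2^{(t_{j-1}-\sigma)j}\big)^k.$$
By Chebyshev's inequality,
$$\|\mathcal T\|_Z\le8\cdot2^{\epsilon_jJ}\,W\big(Tp^CA_{j-1}2^{(t_{j-1}-\sigma)j}\big)^k \tag{4}$$
outside an event of conditional probability at most $(8\cdot2^{\epsilon_jJ/2})^{-pT^2}$.

There are at most $(C2^{dJ})^{N_j}$ such trees for each $J$. For large $C_2$, (4) therefore holds for all of them and all $J$, outside probability $e^{-pT^2}$. Similarly, $\|F_{j,l}\|_X\le8T\sqrt p\,2^{-\sigma j}$ for all $l$, outside probability $e^{-pT^2}$.

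Assign the factor $2^{\epsilon_jJ}$ in (4) to one leaf of level $J$. This replaces $t_{j-1}$ by $t_j$ for that leaf. Choose $C_1\ge\sup_j8p^C2^{-\sigma j/4}$ and put $W'=e^{-\eta_j}W_j$. Then $\|\mathcal T\|_Z\le W'(\mathcal T)$ for all trees of stage $j$ with at most $N_j$ leaves. The case $k=0$ is covered by $\Omega_{j-1}$.

The leaves satisfy the same bound in $X$. By (A) and induction on the number of leaves, so do all these trees. Lemma 4 now gives $\Omega_j$. The total failure probability is at most $\sum_j2\exp(-C_2(j+2)^5T^2)\le e^{-T^2}$. ∎

## 3. Function spaces

We write $\|\cdot\|_p$ for space-time norms and $L^pL^q$ for $L^p_tL^q_x$. The solution of $\Box u=F$ with zero data at $t=0$ is denoted $\Box^{-1}F$. Our bilinear maps are
$$B_1(u,v)=uv,\qquad B_2(u,v)=\Box^{-1}(u\,\Box v).$$
Property (S) holds because $\Box^{-1}$ preserves spatial frequencies and adds spectrum only on the light cone.

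### Standard facts

A $U^2$ atom is a function $\sum1_I(t)f_I$, over a finite partition of $\mathbb R$ into intervals, with $\sum\|f_I\|_{L^2}^2\le1$. These atoms generate the atomic space $U^2$. The space $V^2$ consists of bounded right-continuous $L^2$-valued functions of finite $2$-variation. Put $U^2_\pm=e^{\pm it|D|}U^2$, and likewise $V^2_\pm$. We usually omit the sign.

Let $u_{\le\delta}$ be the smooth restriction of a $\pm$ wave to $|\tau\mp|\xi||\lesssim\delta$, and let $u_{>\delta}=u-u_{\le\delta}$. We use the following facts [KT, HHK, CH].

**(U1)** $U^2\subset V^2\subset L^\infty L^2$, and $e^{\mp it|D|}u(t)$ has limits as $|t|\to\infty$. Estimates for free half-waves in $L^p_t$, $p\ge2$, transfer to $U^2$. For disjoint spatial frequency projections, $\sum\|P_iu\|_{U^2}^2\le\|u\|_{U^2}^2$. Operators $\int k(h,D)u(t-h)\,dh$ with $\int\sup_\xi|k(h,\xi)|\,dh\lesssim1$ are bounded on $U^2$, $V^2$ and $L^pL^2$.

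**(U2)** $\|u_{>\delta}\|_2\lesssim\delta^{-1/2}\|u\|_{V^2}$ and $\|u_{\le\delta}\|_{U^2}\lesssim\delta^{1/2}\|u\|_2$.

**(U3)** For $F\in L^2$,
$$\Big\|\int_0^te^{\pm i(t-t')|D|}F\,dt'\Big\|_{U^2_\pm}\lesssim\sup\Big|\int F\bar\chi\Big|,$$
where $\chi$ has compact time support and $\|\chi\|_{V^2_\pm}\le1$. (This passes from bounded intervals to $\mathbb R$. If the supremum is finite, its tails tend to zero, since $N$ test functions on disjoint intervals have a sum of norm $O(\sqrt N)$.)

**(U4)** If $\|v\|_{V^2}\le1$, then $v=\sum_{k\ge0}v_k$ with $\|v_k\|_{U^2}\lesssim1$ and $\|v_k\|_{L^\infty L^2}\lesssim2^{-k}$. The $v_k$ inherit the spatial frequency support of $v$.

### The norm $X$

Fix $b\in(1/2,1)$. Let $a=3/4$ if $d=2$ and $a=5/4$ if $d\ge3$. Put
$$m_\lambda=\min(1,\lambda),\qquad \omega(\lambda)=m_\lambda^a(1+\lambda)^b.$$

Write $\zeta=(\tau,\xi)$ and $q(\zeta)=\tau^2-|\xi|^2$. Let $P_\lambda$ and $Q_M$ be smooth dyadic projections to $|\zeta|\sim\lambda$ and $M/2\le|q|\le2M$. We decompose functions into *pieces* $\Pi_\alpha u$ of two kinds.

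- *Wave pieces:* $\Pi_\alpha=1_{\pm\tau>0}P_\lambda Q_{\le2^{-10}\lambda m_\lambda}$. Put $M_\alpha=\lambda m_\lambda$ and $x_\alpha(v)=\|v\|_{U^2_\pm}$.
- *Non-wave pieces:* $\Pi_\alpha=P_\lambda Q_M$ with $2^{-10}\lambda m_\lambda<M\lesssim\lambda^2$. Put $M_\alpha=M$ and $x_\alpha(v)=\|v\|_{L^\infty L^2}+m_\lambda^{1/2}\|v\|_2$.

We call $\lambda$ the frequency of the piece. The operators $\Pi_\alpha$ satisfy the kernel condition in (U1) uniformly, because their time kernels are $O(L\langle Lh\rangle^{-2})$ with $L=M_\alpha/\lambda$. Set
$$w_\alpha=1+M_\alpha,\qquad\omega_\alpha=m_\lambda^aw_\alpha^b,\qquad\|u\|_X=\sum_\alpha\omega_\alpha\,x_\alpha(\Pi_\alpha u).$$
Note that $M_\alpha\sim m_\lambda^2w_\alpha$, and that $w_\alpha\sim1+|\zeta|+|q(\zeta)|$ on the spectrum of the piece.

Let $\mathcal X$ consist of the functions with compact spectrum and finite $X$ norm for which $u=\sum\Pi_\alpha u$. The series converges uniformly because $a<d/2$. A free wave $u$ with data $(f_0,f_1)$ satisfies
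$$\|u\|_X\lesssim\sum_\nu\omega(\nu)\big(\|f_{0,\nu}\|_{L^2}+\nu^{-1}\|f_{1,\nu}\|_{L^2}\big), \tag{5}$$
where $\nu$ is the dyadic spatial frequency.

A non-wave piece with $\lambda>1$ is called *fast*, and all other pieces are called *slow*. Every slow piece satisfies $\|v\|_{U^2}\lesssim x_\alpha(v)$. For slow non-wave pieces this follows from (U2), with the sign $+$.

### The seminorm $Z$

The *direction* of a frequency $\xi$ in a $\pm$ wave is $\pm\xi/|\xi|$. It is unchanged by complex conjugation. For a dyadic cube $\kappa\subset\mathbb R^d$, let $u^\kappa$ be the sharp restriction of $u$ to directions in $\kappa$. Two dyadic cubes of equal side are *separated* if their closures are disjoint. Define
$$\|A\|_\kappa=\sup_\psi\|A\psi\|_2,$$
where $\psi$ ranges over free half-waves with $\|\psi(0)\|_{L^2}\le1$ and directions in a single cube separated from $\kappa$.

A *cube function* is a nonnegative function that is constant in $x$ on each unit lattice cube $\mathsf Q$. For such functions $\|A\|_\kappa\le\|A\|_{L^2L^\infty}\le\|A\|_2$. Let $u^*$ be the cube function $\sup_{y\in\mathsf Q}|u(t,y)|$.

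For $\lambda\le1$ put $z_\alpha=0$. For $\lambda>1$, let $z_\alpha(v)$ be the largest of the following quantities.

- For all pieces:
$$\|v\|_\infty,\quad M_\alpha^{-1}\|\Box v\|_\infty,\quad M_\alpha^{-1}\|(\Box v)^*\|_2,\quad(MM_\alpha)^{-1/2}\|(Q_M\Box v)^*\|_2.$$
- For fast pieces, also $\|v^*\|_2$.
- For wave pieces, also the $\ell^2$ norms, over the cubes $\kappa$ of side $\theta\le2$, of
$$\|v^\kappa_{\le\delta}\|_\infty,\qquad\delta^{1/2}\|(v^\kappa_{>\delta})^*\|_2,\qquad\theta^{1/2}\|(v^\kappa)^*\|_\kappa.$$

The dyadic parameters $M,\theta,\delta$ range between $(C\lambda)^{-6d^2}$ and $(C\lambda)^{6d^2}$, for a large fixed $C$. Put $\|u\|_Z=\sum_\alpha\omega_\alpha z_\alpha(\Pi_\alpha u)$.

**Proposition 5.** *These norms satisfy (A), (B) and (C).*

The proof occupies Sections 4–6. We will use two elementary facts. Let $\rho_m(x)=m^d\langle mx\rangle^{-d-1}$. If $f=\sum f_c$ is a decomposition into frequency cubes of side $m$, local orthogonality gives
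$$\rho_m*|f|^2\lesssim\sum_c\rho_m*|f_c|^2. \tag{6}$$
If $f$ has width at most $K$, where $K\ge1$, then $|f|\lesssim\rho_K*|f|$. Hölder's inequality gives, uniformly in $p\ge2$,
$$f^*|_{\mathsf Q}\lesssim K^{d/p}\sum_{\mathsf Q'}\langle\operatorname{dist}(\mathsf Q,\mathsf Q')\rangle^{-d-1}\|f\|_{L^p(\mathsf Q')},\qquad (f^*)^2\lesssim K^d\rho_1*|f|^2. \tag{7}$$

## 4. Transversal waves

For a grid of spatial cubes $\mathsf Q$ of side $1/m$, put
$$\|G\|_{[m]}^2=m^d\int\sum_{\mathsf Q}\|G(t)\|_{L^1(\mathsf Q)}^2\,dt.$$
Then $\|G\|_{[m]}\le\min(\|G\|_2,\ m^{d/2}\|G\|_{L^2L^1})$.

**Lemma 6.** *Let $u,v$ have $U^2$ norms at most $1$ and directions in separated cubes of side $\theta$. If one of them has width at most $K$, then*
$$\|uv\|_2\lesssim K^{(d-1)/2}\theta^{-1/2}. \tag{8}$$
*With no assumption on widths, for every $m>0$,*
$$\|uv\|_{[m]}\lesssim m^{(d-1)/2}\theta^{-1/2}. \tag{9}$$

*Proof.* We may take $u,v$ to be free $+$ waves. Their directions differ by at least $\theta$ in some fixed coordinate $i$. The convex function $\eta_i\mapsto|\eta|+|\xi-\eta|$ therefore has derivative at least $\theta$ in absolute value on the interaction set. So the integral of $\delta(\tau-|\eta|-|\xi-\eta|)$ over that set is at most $2K^{d-1}/\theta$. Plancherel and Cauchy–Schwarz give (8).

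For (9), observe that $\|uv\|_{[m]}^2\lesssim\iint(\rho_m*|u|^2)(\rho_m*|v|^2)$. Apply (6), and then (8) to translates of the cube-localized waves. ∎

**Lemma 7.** *Let $R\ge2$ and $\|u\|_{U^2}\le1$. Suppose $u$ has spatial frequencies $|\xi|\le R$ and directions in a cube $\kappa$ of side $\theta\ge1/R$. Then $u^*\le A+B$ for cube functions with*
$$\|A\|_2\le R^C,\qquad\|B\|_\kappa\lesssim R^{-1}.$$

*Proof.* Write $\lessapprox$ for an inequality up to a factor $R^C$. By atomic decomposition and conjugation, we may take $u$ and the test waves $\psi$ to be normalized free $+$ waves.

**Claim.** Let $u$ have frequencies in a unit cube centred at $\mu e'$, where $|e'|=1$ and $\theta^{-2}\ll\mu\lessapprox1$. For $0<\delta<1$ there is a set $E$ such that
$$\int_E|u|^2\lessapprox\delta^{-C},\qquad\int_{E^c}|u\psi|^2\lessapprox\delta^c.$$
The second bound holds for every $\psi$ with frequencies in a unit cube centred at any $\lambda e$ with $|e|=1$, $|e-e'|\ge\theta/2$ and $\lambda\gg\theta^{-2}$.

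*Step 1: the Claim implies the lemma.* By (7) and (8), frequencies below $R^{-10d}$ in either $u$ or $\psi$ contribute $O(R^{-1})$ to $\|u^*\psi\|_2$. We put the low part of $u$ into $B$. We may ignore the low part of $\psi$, since $B$ can be replaced by $\min(B,u^*)$.

Cut the remaining frequencies into cubes of side $m=cR^{-10d-2}$. There are $\lessapprox1$ resulting waves $u_c$, and $(u_c^*)^2\lesssim\rho_m*|u_c|^2$. After rescaling, apply the Claim to each $u_c$, with $\delta$ a large negative power of $R$.

Split $|u_c|^2$ into its parts on $E$ and $E^c$, convolve with $\rho_m$, take square roots, and sum over $c$. This gives $A$ and $B$, which are comparable to cube functions. The bound for $B$ follows by moving the convolution onto $|\psi|^2$ and using (6).

*Step 2: the kernel.* Let $\mathcal K_{\lambda e}$ be the kernel of $e^{it|D|}$ with a smooth unit-scale cutoff around $\lambda e$. Let $\Sigma_{\lambda e}=\{|x+te|\le C|t|/\lambda\}$. Then
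$$|\mathcal K_{\lambda e}(t,x)|\lesssim\begin{cases}\langle x+te\rangle^{-10d}&\text{off }\Sigma_{\lambda e},\\ \langle t/\lambda\rangle^{-1/2}\langle|t|-|x|\rangle^{-2}&\text{on }\Sigma_{\lambda e}.\end{cases} \tag{10}$$
The first bound is nonstationary phase. The second is trivial for $|t|\le\lambda$. For $|t|>\lambda$, it follows by convolving a Schwartz function with the standard bound $\lambda^d(\lambda|t|)^{-(d-1)/2}\langle\lambda(|t|-|x|)\rangle^{-N}$ for the dyadic kernel.

By $TT^*$ and Schur's test, every weight $V\ge0$ satisfies
$$\int V|\psi|^2\lesssim\sup_{z_0}\int|\mathcal K_{\lambda e}(z)|\,V(z_0+z)\,dz. \tag{11}$$
The same holds for $u$, with $\mathcal K_{\mu e'}$.

*Step 3: choice of $E$.* A *tube* is a set $\{|x-x_0+te|\le1\}$ with $|e|=1$ and $|e-e'|\ge\theta/2$. Consider a line $x=x_1-te$ inside either convex half of $\Sigma_{\mu e'}$. Along it, $|t|-|x|$ has derivative $\pm(1-e\cdot e'+O(1/\mu))$, which has size $\gtrsim\theta^2$. Outside $\Sigma_{\mu e'}$, (10) gives $|\mathcal K_{\mu e'}(z)|\lessapprox\langle z\rangle^{-10d}$.

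Hence the integral of $|\mathcal K_{\mu e'}|$ over the part of any tube where $|z|\ge L$ is $\lessapprox L^{-1/2}$. By (11), a union $E$ of $N$ tubes satisfies
$$\int_E|u|^2\lessapprox\min_{L\ge1}\big(L^{d+1}+NL^{-1/2}\big)\lesssim N^{1-1/(2d+4)}.$$
Add tubes to $E$ as long as one of them increases $\int_E|u|^2$ by at least $\delta$. This stops after $\lessapprox\delta^{-C}$ steps. Then $\int_E|u|^2\lessapprox\delta^{-C}$, and $1_{E^c}|u|^2$ has integral at most $\delta$ on every tube.

*Step 4: flux through cones.* Integrating the energy flux over the cones $|t|-|x|=\text{const}$ gives, for every free wave $\Phi$,
$$\iint\langle|t|-|x|\rangle^{-2}\Big|\nabla\Phi+\operatorname{sgn}(t)\frac{x}{|x|}\partial_t\Phi\Big|^2\lesssim\|\nabla_{t,x}\Phi(0)\|_{L^2}^2.$$
Take $\Phi=(\partial_t-e\cdot\nabla)^{-1}u$, so that $\|\nabla_{t,x}\Phi(0)\|_{L^2}\lesssim\theta^{-2}$. On $\Sigma_{\lambda e}$ we have $\operatorname{sgn}(t)x/|x|=-e+O(1/\lambda)$.

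Let $S$ be the supremum of $\|\langle|t|-|x|\rangle^{-1}u\|_{L^2(\Sigma_{\lambda e})}$ over normalized waves with frequencies in the cube of $u$. Restrict time to a bounded interval, so that $S$ is finite. Since $\partial_t\Phi$ has frequencies in the same cube,
$$S\lesssim\theta^{-2}+\lambda^{-1}\theta^{-2}S.$$
Thus $S\lesssim\theta^{-2}$, uniformly in the interval.

*Step 5: conclusion.* Apply (11) with $V=1_{E^c}|u|^2$. By Step 3, the complement of $\Sigma_{\lambda e}$ and the region $|x+te|\le L$ contribute $O(L^d\delta)$. On the remaining region $|t|/\lambda\gtrsim L$, so (10) and Step 4 bound its contribution by $\lessapprox L^{-1/2}$. Taking $L=\delta^{-1/(d+1)}$ proves the Claim. ∎

**Lemma 8.** *Let $u,v$ be slow pieces with $U^2$ norms at most $1$. Let $\mu$ and $\lambda$ be the smaller and the larger of their frequencies. For dyadic $M\lesssim\lambda^2$ put $\theta=(M/\lambda\mu)^{1/2}$ and $\bar\theta=\min(1,\theta)$. There is $G_M$ such that $uv-G_M$ has spectrum in $|q|\le M/4$ and:*

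1. *$(M/\lambda)^{1/2}\|G_M\|_2\lesssim\mu^{d/2}\bar\theta^{1/2}$.*
2. *$(M/\lambda)^{1/2}\|G_M\|_{[m]}\lesssim m^{(d-1)/2}(\mu\bar\theta)^{1/2}+m^{d/2}$ for $0<m\le1$.*
3. *If $\mu>1$, $\theta\ge\mu^{-d}$ and $z_\alpha(u)\le1$, then $(M/\lambda)^{1/2}\|G_M\|_2\lesssim(\mu\bar\theta)^{1/2}+1$.*

*If we only know $\|v\|_{V^2}\le1$, the same bounds hold with an extra factor $\log R$. Here $R=C(2+\lambda_u+\mu^{-1}+m^{-1}+\theta^{-1})$, $\lambda_u$ is the frequency of $u$, and $m=1$ in parts 1 and 3.*

*Proof.* Choose dyadic $\delta\sim cM/\lambda$ and $\vartheta\sim\min(2,c\theta)$, with $c$ small and with $\vartheta=2$ when $c\theta\ge2$. The Whitney decomposition of pairs of directions gives
$$uv=\sum_{\vartheta\le\theta'\le1}\ \sum_{\kappa\sim\kappa'}u^\kappa v^{\kappa'}+\sum_{\kappa\approx\kappa'}u^\kappa v^{\kappa'}.$$
In the first sum, which we call $G'$, the cubes are separated and have side $\theta'$. In the second they have side $\vartheta$ and are not separated. Each cube has $O(1)$ partners.

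Null vectors with time components $\tau_1,\tau_2$ and directions $e_1,e_2$ satisfy $q(\zeta_1+\zeta_2)=\tau_1\tau_2|e_1-e_2|^2$. So for $\kappa\approx\kappa'$, the spectrum of $u^\kappa_{\le\delta}v^{\kappa'}_{\le\delta}$ lies in $|q|\lesssim\lambda\mu\vartheta^2+\lambda\delta\ll M$. We therefore take $G_M=G'+G''$, where
$$G''=\sum_{\kappa\approx\kappa'}\big(u^\kappa_{>\delta}v^{\kappa'}+u^\kappa_{\le\delta}v^{\kappa'}_{>\delta}\big).$$

For $G''$, use Cauchy–Schwarz in $\kappa$ at fixed time, and then (U2).

- In part 1, Bernstein's inequality for the lower-frequency factor gives $\delta^{-1/2}\mu^{d/2}\vartheta^{(d-1)/2}$.
- In part 2, use $\|G''\|_{L^2L^1}\lesssim\delta^{-1/2}$.
- In part 3, the definition of $z_\alpha$ gives $\delta^{-1/2}$.

These bounds need only $v\in V^2$.

The term $G'$ is present only if $\theta\lesssim1$. Use (8), (9), or the definition of $z_\alpha$, respectively, and sum over $\kappa$ by (U1). The resulting bounds are $\theta^{-1/2}$ times $\mu^{(d-1)/2}$, $m^{(d-1)/2}$ and $1$. Since $(M/\lambda)^{1/2}=\mu^{1/2}\theta$, parts 1–3 follow.

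If $v\in V^2$, decompose $v$ in $G'$ by (U4). Treat the terms with $k\le C\log R$ as above. For larger $k$, Lemma 7 with parameter $2^{ck}\ge R$ gives
$$\|u^\kappa v_k^{\kappa'}\|_2\lesssim2^{-k}\|A\|_2+\|B\|_\kappa\lesssim2^{-ck}.$$
There are $O(R^d)$ pairs of cubes. So these terms contribute $O(R^{-10d})$ in $L^2$, which is acceptable. ∎

## 5. Proof of (B) and (C)

If $v$ has width at most $K$, then (7) and (8) give
$$\|v\|_\infty\lesssim K^{d/2}\|v\|_{L^\infty L^2},\qquad\|v^*\|_2\lesssim K^{d/2}\|v\|_2,\qquad\theta^{1/2}\|(v^\kappa)^*\|_\kappa\lesssim K^d\|v^\kappa\|_{U^2}.$$
By (U2), a piece with $x_\alpha(v)\le1$ satisfies
$$\|\Box v\|_{L^\infty L^2}+m_\lambda^{1/2}\|\Box v\|_2\lesssim M_\alpha,\qquad\|Q_M\Box v\|_2\lesssim(Mm_\lambda w_\alpha)^{1/2}. \tag{12}$$
Together with (U1) and (U2), these bounds give $z_\alpha\lesssim K^dx_\alpha$. This proves (B).

We turn to (C). For functions of height at most $\Lambda$, the definition of $Z$ involves $\lesssim(\log\Lambda)^C\le p^C\Lambda^{C/p}$ quantities. It suffices to treat each one.

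Each is a norm $\|v\|_E$, or an $\ell^2_\kappa$ sum of such norms. Here $v$ is a fixed multiplier applied to $u$, with the normalizing constant included, and $\|v\|_E$ is one of $\|v\|_\infty$, $\|v^*\|_2$, $\|v^*\|_\kappa$.

Let $v_i$ correspond to $u_i$, and let $v=\sum H_iv_i$. In the three cases define $y_i$ to be, respectively,
$$\|v_i\|_\infty+\Lambda^{-C}\|v_i\|_6,\qquad\|v_i^*\|_2,\qquad\|v_i^*\|_\kappa+\Lambda^{-C}\|v_i\|_{U^2}.$$
For large $C$, the $L^6$ Strichartz estimate and (U1) give $\omega_\alpha\|y_i\|_{\ell^2_\kappa}\lesssim\|u_i\|_Y$. We may therefore fix $\kappa$, normalize $\sum y_i^2=1$, and prove
$$\|v\|_{L^2(\Omega;E)}\lesssim(2p)^{k/2}\Lambda^{C/p}. \tag{13}$$

In the first case, $\|v\|_\infty\lesssim\Lambda^{(d+1)/p}\|v\|_p$, and $\|v_i\|_p\le\Lambda^{C/p}y_i$ by interpolation. Scalar hypercontractivity and Minkowski's inequality give (13).

For the other two cases define the cube function
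$$U|_{\mathsf Q}=\sum_{\mathsf Q'}\langle\operatorname{dist}(\mathsf Q,\mathsf Q')\rangle^{-d-1}\Big(\sum_i(v_i^*)^2\Big)^{1/2}\Big|_{\mathsf Q'},$$
and put $\Xi=v^*/U$, with $\Xi=0$ where $U=0$. By (7) and hypercontractivity, at every point,
$$\|\Xi\|_{L^{2p}(\Omega)}\le\Theta_0:=C(2p)^{k/2}\Lambda^{d/p}.$$
In the second case $\|U\|_2\lesssim1$, and (13) follows.

In the third case $\|U\|_\kappa\lesssim1$. Apply Lemma 7 to each $v_i$, with $R=D(C\Lambda)^C$. This gives $U\le A+B$ with $\|A\|_2\le R^{C'}$ and $\|B\|_\kappa\lesssim D^{-1}$. Put $\Theta=\Theta_0R^{C'/p}$. Since $\Xi\le(\sum|H_i|^2)^{1/2}$,
$$v^*\le\Theta U+A\,\Xi1_{\Xi>\Theta}+\Big(\sum|H_i|^2\Big)^{1/2}B.$$

Measure each term in $\|\cdot\|_\kappa$ and then in $L^2(\Omega)$. The first is $O(\Theta)$ and the third is $O(1)$. The second is a cube function, so we may bound it in $L^2$. It is at most $\Theta$, because
$$\|\Xi1_{\Xi>\Theta}\|_{L^2(\Omega)}\le\Theta^{1-p}\Theta_0^p=\Theta R^{-C'}.$$
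Finally $D^{1/p}\le e$, so (13) follows. This proves (C).

## 6. Proof of (A)

By summation, it suffices to consider two pieces $u,v$ with indices $\alpha_1,\alpha_2$. We assume that both have $x_\alpha\le1$ and that one of them, the *good* piece, also has $z_\alpha\le1$. We must prove
$$\|uv\|_X+\|\Box^{-1}(u\Box v)\|_X\lesssim\omega_1\omega_2.$$

The subscripts $1,2$ refer to the inputs, and $0$ refers to an output index $\alpha_0$. Put $m_i=m_{\lambda_i}$ and $m=\min(m_0,m_1,m_2)$.

In a nonzero interaction the two largest $\lambda_i$ are comparable. The weight $1+|\zeta|+|q(\zeta)|$ is even and submultiplicative up to a constant. Hence $w_0\lesssim w_1w_2$ and $w_2\lesssim w_0w_1$. For $a',b'>0$, summing over the possible outputs gives
$$\sum_{\alpha_0}m_0^{a'}w_0^{b'}\lesssim\max(m_1,m_2)^{a'}(w_1w_2)^{b'}, \tag{14}$$
$$\sum_{\alpha_0}m_0^{a'}w_0^{b-1}\lesssim(w_1/w_2)^{1-b}\log(2+\lambda_1). \tag{15}$$
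To see (14), note that either $\lambda_0$ takes $O(1)$ values, or $\lambda_0\lesssim\lambda_1\sim\lambda_2$ and we can use $w_0\lesssim(1+\lambda_0)^2$. For (15), note that only $O(\log(2+\lambda_1))$ values $\lambda_0>1$ occur.

Put $F=\Pi_{\alpha_0}(u\Box v)$. Hölder's inequality and (12) give
$$\|\Pi_{\alpha_0}(uv)\|_{L^\infty L^2}\lesssim m^{d/2},\qquad\|\Pi_{\alpha_0}(uv)\|_2\lesssim m^{d/2}\ \text{ if }u\text{ or }v\text{ is fast}, \tag{16}$$
$$\|F\|_{L^\infty L^2}+m_2^{1/2}\|F\|_2\lesssim m^{d/2}M_2,\qquad m_2^{1/2}\|F\|_{L^1L^2}\lesssim m^{d/2}M_2\ \text{ if }u\text{ is fast}. \tag{17}$$
Here, if some $\lambda_i\le1$, we use Bernstein's inequality at the lowest frequency. Otherwise we put the good piece in $L^\infty_x$. If the output is further restricted to spatial frequency $\nu<m$, Bernstein's inequality from $L^1_x$ to $L^2_x$ replaces $m$ by $\nu$.

### The product

By (U2), $x_{\alpha_0}$ is controlled by the sum of the $L^\infty L^2$ and $L^2$ norms. So (14) and (16) settle the case where an input is fast. They also bound all the $L^\infty L^2$ terms in $\|uv\|_X$.

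Suppose both inputs are slow, with smaller frequency $\mu$ and larger frequency $\lambda$. The spectrum of $uv$ lies in $|q|\lesssim\lambda(\mu+1)$. Thus only $\theta\lesssim1+\mu^{-1/2}$ matters in Lemma 8. Use part 1 of the lemma if $\mu\le1$ or $\theta<\mu^{-d}$, and part 3 otherwise. This gives
$$S:=\sum_MM^{1/2}\|Q_M(uv)\|_2\lesssim\lambda^{1/2}m_\mu^a(1+\mu)^{1/2}.$$

The remaining terms of $x_{\alpha_0}(\Pi_{\alpha_0}(uv))$ are $\lesssim(m_0w_0)^{-1/2}S$. For wave outputs this uses (U2) and the identity $\Pi_{\alpha_0}(uv)=\sum_MQ_M\Pi_{\alpha_0}(uv)$. The identity holds because $uv\in L^6L^2$ by the Strichartz estimate, so no free wave is left over.

Now (14), with exponents $a-\frac12$ and $b-\frac12$, bounds the total by
$$m_\lambda^{a-1/2}(w_1w_2)^{b-1/2}S\lesssim\omega_1\omega_2.$$

### The Duhamel term: non-wave outputs

Let $G=-q(D)^{-1}F$. Then $\Box^{-1}F$ equals $G$ minus the free wave with the data of $G$. By (17), and Bernstein's inequality in time if $\lambda_0\le1$,
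$$\|G\|_X\lesssim\omega_0L,\qquad L:=\frac{M_2}{M_0}\Big(\frac{m_0}{m_2}\Big)^{1/2}m^{d/2}.$$
By (5) and the remark after (17), the free wave has norm at most a constant times
$$L\lambda_0\sum_{\nu\lesssim\lambda_0}\frac{\omega(\nu)}{\nu}\min(1,\nu/m)^{d/2}.$$

If $M_0\ll\lambda_0^2$, only $\nu\sim\lambda_0$ occurs, and this is $O(\omega_0L)$. Otherwise the sum is $\lesssim m_0^{a-1}(m_0/m)^{(1-a)_+}$, and $\lambda_0m_0^{a-1}\lesssim\omega_0$ because $2b>1$. Since $(1-a)_+\le d/2-a$, both cases give
$$\frac{\|\Box^{-1}F\|_X}{\omega_1\omega_2}\lesssim\frac{w_2^{1-b}}{w_0^{1-b}w_1^b}\;m_0^{d/2-a}\,\Big[\Big(\frac{m_2}{m_0}\Big)^{3/2-a}\Big(\frac m{m_1}\Big)^a\Big]. \tag{18}$$

The bracket is bounded if $m_2\lesssim m_0$. Otherwise it is comparable to $(m_0/m_1)^{2a-3/2}$, which is bounded because $a\ge3/4$. By (15), the sum of (18) over $\alpha_0$ is $\lesssim w_1^{1-2b}\log(2+\lambda_1)\lesssim1$.

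### The Duhamel term: wave outputs

Factor $\Box$ into two half-wave operators. One factor is elliptic of size $\lambda_0$ on the spectrum of $F$. Invert it, apply (U3) to the other factor, and subtract a free wave to restore zero data. This yields
$$\|\Box^{-1}F\|_X\lesssim\frac{\omega_0}{\lambda_0}\sup_\chi\Big|\iint u\,\Box v\,\chi\Big|, \tag{19}$$
where $\chi\in L^2$ is a wave piece of frequency $\lambda_0$ with $\|\chi\|_{V^2}\le1$.

If $u$ is fast, the $L^1L^2$ bound in (17) shows that (19) is $O(\omega_0L)$. So (18) applies again.

Let $u$ be slow. Put $\mu=\min(\lambda_0,\lambda_1)$, $\lambda=\max(\lambda_0,\lambda_1)$ and $\lambda_*=\min_i\lambda_i$. Also put
$$h=\lambda_*^{1/2}m^{(d-1)/2},\qquad\ell=\log(2+\lambda_1+m^{-1}).$$
We claim that
$$\Big|\iint u\,\Box v\,\chi\Big|\lesssim(m_2w_2\lambda)^{1/2}\,h\,(1+\mu/\lambda_2)^{1/4}\ell^2. \tag{20}$$

Apply Lemma 8 to $u\chi$. The integral equals $\sum_M\iint(Q_M\Box v)G_M$. By (12) and part 1, the terms with $\theta<(m/\mu)^d$ contribute $\lesssim(m_2w_2\lambda)^{1/2}m^{d/2}\ell$, which is acceptable.

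There remain $O(\ell)$ values of $M$. For each of them $\log R\lesssim\ell$. Also $\mu\bar\theta\lesssim\lambda_*$, because $M\lesssim\lambda_2^2$. There are four cases.

- If $m=\mu$, use part 1.
- If $m=\lambda_2$, use part 2. The rescaled form of (7) bounds the pairing by $\|Q_M\Box v\|_2\|G_M\|_{[m]}$.
- If all frequencies exceed $1$ and $u$ is good, use part 3.
- If all frequencies exceed $1$ and $v$ is good, bound the pairing by $\|(Q_M\Box v)^*\|_2\|G_M\|_{[1]}$. Then use part 2 and
$$\|(Q_M\Box v)^*\|_2\lesssim(Mw_2)^{1/2}(1+\mu/\lambda_2)^{1/4}.$$
For $M\ge\lambda_2^{-6d^2}$ this inequality is part of the definition of $z_\alpha$. Otherwise $M\ge\mu^{-2d}$ forces $\mu\ge\lambda_2^{3d}$, and the inequality follows from (7) and (12).

This proves (20).

Since $b>1/2$, we have $(m_2w_2)^{1/2}/\omega_2\lesssim\lambda_2^{1/2}/\omega(\lambda_2)$. Therefore (19) and (20) give
$$\frac{\|\Box^{-1}F\|_X}{\omega_1\omega_2}\lesssim\frac{h\,\ell^2}{\omega(\lambda_*)}\times\begin{cases}1,&\lambda_*=\lambda_1,\\ (\lambda_2/\lambda_1)^{1/4},&\lambda_*=\lambda_2,\\ \dfrac{\omega(\lambda_0)^2/\lambda_0}{\omega(\lambda_1)^2/\lambda_1},&\lambda_*=\lambda_0.\end{cases}$$
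The last factor is $\lesssim(\lambda_*/\lambda_1)^c$ for some $c>0$, because $a,b>1/2$. Moreover,
$$h/\omega(\lambda_*)\sim\min\big(\lambda_*^{d/2-a},\ \lambda_*^{1/2-b}\big).$$
These powers absorb $\ell^2$ and make the sum over $\lambda_0$ bounded. This proves (A) and completes the proof of Proposition 5. ∎

## 7. Proof of Theorem 1

Fix $b\in(1/2,\min(r,1))$.

**The equation and uniqueness.** We have $2\mathcal N(u,v)=\Box(uv)-u\Box v-v\Box u$. Expanding $\Gamma$ in a power series turns (1) into
$$\phi^i=\phi^{(1),i}+\sum_{|I|\ge1,\,j,k}c^i_{Ijk}\big[B_2(\phi^I,\phi^j\phi^k)-B_2(\phi^I\phi^j,\phi^k)-B_2(\phi^I\phi^k,\phi^j)\big]. \tag{21}$$
Here $\phi^{(1)}$ is the free wave with the given data, $\phi^I$ is a monomial, and $|c^i_{Ijk}|\le C^{|I|}$.

By (A), the maps $B_i$ extend continuously to the completions, which we again call $X$ and $Y$. For a small fixed $\varrho$, the series in (21) converges in $X$ on the class
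$$\mathcal U=\{\phi:\ \phi^I\in Y\text{ and }\|\phi^I\|_Y\le\varrho^{|I|}\text{ for all }|I|\ge1\}.$$
By a solution we mean an element of $\mathcal U$ satisfying (21). When $r>1$, the solution constructed below is a $C^1$ limit of smooth solutions, so it also satisfies (1) in the usual distributional sense.

Solutions are unique in $\mathcal U$. Indeed, for two solutions with the same data, (A) gives $\|\phi^I-\psi^I\|_X\le(C\varrho)^{|I|-1}\|\phi-\psi\|_X$. Then (21) gives $\|\phi-\psi\|_X\le C\varrho^2\|\phi-\psi\|_X$.

**Existence.** Iterating (21) expresses $\phi^{(N)}$ as a linear combination of trees with $N$ leaves, each a component of $\phi^{(1)}$. The absolute values of the coefficients sum to at most $C^N$. This is because their generating function is majorized by the analytic solution of $y=x+\sum_{l\ge3}(Cy)^l$.

Let $F_{j,l}$ be $c\|f\|_{\mathcal H^s}^{-1}2^{(r-b)j}$ times the $l$-th component of the free wave with data $f_j^\omega-f_{j-1}^\omega$, where $f_{-1}^\omega=0$. Each real or imaginary part of a Gaussian multiplies at most two packets, located at $\pm k$.

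By (5), the hypotheses of Theorem 3 hold with $\sigma=s-r$. At low frequencies the sum in (5) is dominated by $\sum_{\nu\le1}\nu^{1/4}$ times the $\mathcal H^s$ norm, by the choice of $a$.

Therefore, with probability at least $1-e^{-T^2}$, every tree in the original blocks, with levels $j_1,\dots,j_N$, satisfies
$$\|\mathcal T\|_Y\le\prod_{i=1}^NCT\|f\|_{\mathcal H^s}\,2^{-(r-b+\sigma/2)j_i}. \tag{22}$$

Next, $\|u\|_{\mathcal E^b}\lesssim\|u\|_Y$. The Hölder part follows from the $L^\infty$ term in $z_\alpha$ and from Bernstein's inequality at low frequencies. The $E^b$ part is immediate for pieces with $\lambda\le1$ or $|\xi|\sim\lambda$. Every other piece has $\omega_\alpha\sim\lambda^{2b}\ge\lambda$, which suffices because $L^2\subset E^b$.

A tree as in (22) has height $O(N2^{\max j_i})$. Hence
$$\|\mathcal T\|_{\mathcal E^r}\lesssim(N2^{\max j_i})^{r-b}\|\mathcal T\|_Y.$$

For small $\varepsilon_0$, the full sum over trees and levels thus converges absolutely in $Y\cap\mathcal E^r$, with the bound in assertion 2. Each monomial $\phi^I$ is also a sum of trees, so $\phi\in\mathcal U$ and $\phi$ solves (21).

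Restricting to levels at most $J$ gives $\phi_J$, and absolute convergence gives $\phi_J\to\phi$. The term $\phi_J^{(N)}$ has height $O(N2^J)$ and supremum norm at most $2^{-N}$. So $\phi_J$ is smooth and solves (1) classically.

**Scattering.** Non-wave pieces are band-limited functions in $L^2(\mathbb R^{1+d})$. They and their derivatives therefore tend to zero in $L^2_x$ as $|t|\to\infty$. The same holds for $(\partial_t\mp i|D|)$ applied to a wave piece. Wave pieces scatter by (U1). Hence each tree scatters, and so does their uniformly convergent sum.

**Dependence on the data.** Apply Theorem 3 simultaneously to the normalized blocks of $f$, $f'$ and $f-f'$. Telescope each tree in its leaves. This gives (2). ∎

## 8. Proof of Theorem 2

In the complex stereographic coordinate the equation is
$$\Box\phi=\frac{2\bar\phi}{1+|\phi|^2}\,\mathcal N(\phi,\phi).$$
Hence $\Box\phi^{(3)}=2\overline{\phi^{(1)}}\,\mathcal N(\phi^{(1)},\phi^{(1)})$.

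Take a real Schwartz function $h\ne0$ with $\hat h$ supported in a small ball on which $\varphi=1$. For $k\ge0$ put
$$N_k=8^k,\qquad v_k=N_k^{-1/2}\cos(t|D|)(he^{iN_kx_1}),\qquad\gamma_k=g_{N_ke_1}.$$
For $f=(\sum a_kv_k(0),0)$ with $a_k\ge0$, we have $\phi^{(1)}=\sum a_k\gamma_kv_k$.

Let $\chi=\vartheta(t)h(x)e^{-ix_1}$, where $\vartheta\ge0$ is a bump function of integral $1$ near $t=0$. Let $\Psi=\Box\chi$. The relation $N_{k_2}+N_{k_3}=N_{k_1}+1$ forces $\{k_2,k_3\}=\{k_1,0\}$. Therefore, for finite sums,
$$\langle\phi^{(3)},\Psi\rangle=2a_0\gamma_0\Big(c_0a_0^2|\gamma_0|^2+2\sum_{k\ge1}c_ka_k^2|\gamma_k|^2\Big),\qquad c_k=\iint\chi\,\bar v_k\,\mathcal N(v_k,v_0). \tag{23}$$

We can write $v_k=\frac12N_k^{-1/2}\sum_\pm e^{iN_k(x_1\pm t)}h_k^\pm$. Here $h_k^\pm\to h(x\pm te_1)$ uniformly, with derivatives, for bounded $t$. The cross terms oscillate in $t$ and vanish in the limit. Thus
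$$c_k\to c=\frac i4\sum_\pm\iint\chi\,h(x\pm te_1)^2\,(\pm\partial_t-\partial_1)v_0.$$
As $\vartheta$ concentrates at $0$, $c$ tends to $\frac12\int h^4>0$. Fix $\vartheta$ so that $\operatorname{Re}c>0$.

For assertion 1, take all $a_k$ equal to one small positive number. Then $f\in\mathcal H^s$ for every $s<1/2$. Almost surely $\gamma_0\ne0$ and $\sum|\gamma_k|^2=\infty$, so (23) diverges.

For assertion 2, choose $\eta>0$ with $11\eta<\epsilon(1/2-s)$. Let $f_k$ have $a_0=N_k^{-3\eta}$, $a_k=N_k^{-4\eta}$, and all other coefficients zero. Let $f_k'$ be the same with $a_k=0$. Both have norm $O(N_k^{-3\eta})$ in $\mathcal H^{1/2+\eta}$.

Apply Theorem 1 with $T=2$ to each. With probability at least $1-2e^{-4}$, both solutions are global and smooth, and by (23),
$$\langle\phi-\phi',\Psi\rangle=4c_k\gamma_0|\gamma_k|^2N_k^{-11\eta}+O(N_k^{-12\eta}).$$
For large $k$ this has size $\gtrsim N_k^{-11\eta}$ with probability at least $1/2$. Since $\|f_k-f_k'\|_{\mathcal H^s}\lesssim N_k^{s-1/2}$, the assertion follows. ∎
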